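\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,enumitem,hyperref}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}
\let\phi=\varphi
\let\hat=\widehat
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[proposition]{Definition}

\begin{document}

\title[Martin boundaries and generating sets]{On the dependence of the Martin boundary of a group on the generating set and on the eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}

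\begin{abstract}
We study a family of symmetric, finitely supported random walks on the right-angled Artin group $(\Z^d*\Z)\times\Z^k$, $d\ge7$, regarded as a medium made of two kinds of flat layers glued along copies of $\Z^k$.
(i) We compute the Laplace transforms of the Green's functions along the interfaces.
(ii) We find all limits of the Martin kernel, and hence the full and minimal Martin boundaries.
(iii) We prescribe the topology of the components of the $r$-Martin boundary, at finitely many values of $r$ at once, by choosing the generating set.

It follows that the homeomorphism type of the Martin boundary is not an invariant of a finitely generated group: the simple random walks on the Cayley graphs of $(\Z^7*\Z)\times\Z^2$ have infinitely many pairwise non-homeomorphic Martin boundaries. It also follows that stability in the sense of Picardello and Woess can fail on a Cayley graph.

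We adapt an idea of Franceschi, Kourkova and Petit: all layers share the variable dual to the interface, while each kind of layer has its own kernel and its own transverse variable.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Background, aims and method}

Let $\mu$ be a symmetric probability measure with finite generating support on a group $G$, and let $R$ be the radius of convergence of $\sum_n\mu^{*n}(e)r^n$. For $0<r<R$, the $r$-Martin boundary is the compact space of limits at infinity of the normalised Green's functions of $r\mu$. The usual Martin boundary corresponds to $r=1$, and $R>1$ when $G$ is nonamenable. We address two questions.
\begin{enumerate}[label=(Q\arabic*)]
\item Is the homeomorphism type of the Martin boundary determined by $G$?
\item For a fixed walk, is the $r$-Martin boundary the same for all $r\in(0,R)$?
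\end{enumerate}
A positive answer to (Q2) is part of the property that Picardello and Woess \cite{PW} call \emph{stability}; see also \cite[\S28]{Wbook} and \cite{DG}.

Both answers are positive for abelian groups \cite{NS}, for hyperbolic groups \cite{Ancona}, for free products of abelian groups \cite{WMartin,Dussaule}, and for groups that are hyperbolic relative to virtually abelian subgroups \cite{DGGP,DG,DPT}. The failures known to us all lie outside the above framework. The boundary of $\Z^d$ changes when a drift is added \cite{NS}. Measures with infinite support can have exotic boundaries \cite{BL,Gouezel}. At the endpoint $r=R$, the boundary of a free product can depend on the walk, as shown by Woess \cite{WMartin} and by Dussaule and Gekhtman \cite{DG}. Finally, reflected walks, which are not group-invariant, can have unstable boundaries \cite{IR,IKR}. As far as we know, (Q1) and (Q2) have remained open. The analogue of (Q1) for CAT(0) boundaries was answered negatively by Croke and Kleiner \cite{CK}.

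\medskip
We answer both questions negatively, for simple random walks on $G=(\Z^d*\Z)\times\Z^k$. The results are the following.
\begin{enumerate}[label=(\roman*)]
\item The Laplace transforms of the Green's functions along $\Z^k$ are explicit. They converge on a convex body $D\subset\R^k$, whose boundary carries two kinds of singularities. One kind occupies a closed set $E\subset\partial D$.
\item The full and minimal Martin boundaries are determined, and the cohomology of $E$ is a topological invariant of each.
\item The set $E$ can be prescribed by choosing the generating set, independently for finitely many values of $r$.
\end{enumerate}

Our starting point is the kernel method of Franceschi, Kourkova and Petit \cite{FKP} for a diffusion in two half-planes. They use one variable $x$ along the interface and independent variables $y,z$ in the two layers. The minimal boundary is then read on the zero sets of the two kernels, cut off at the first branching point met by $x$. In their model $x$ ranges over an interval, and comparing the branching points at its two ends gives four configurations. Here the interval becomes the body $D$, the comparison is made at every point of $\partial D$, and its outcome is the set $E$.

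Our medium has infinitely many layers, so the kernels contain unknown functions of $x$. For fixed $x$ we find them by the classical computation for free products \cite{WFree,CS}. The existence of two regimes in that computation is also classical \cite{Cartwright,CG}. For product walks, the minimal boundary is described by \cite{Molchanov,PW}; see \cite{DGP} for space-time chains. Full boundaries of products have been obtained from uniform local limit theorems, as for trees in \cite{Lalley} and \cite[\S28]{Wbook}. In our case the type of singularity changes along $\partial D$, and we avoid uniform expansions, as well as the contour integrals of \cite{FKP}. We use instead an exchange of steps in the manner of Chung and Erd\H os \cite{CE}, an exchangeability argument of de Finetti type, and a one-big-jump estimate in the spirit of \cite{CNW}.

\medskip
\textbf{Plan of the article.}
Sections~\ref{s:model} and~\ref{s:green} introduce the walks and the kernels, and Section~\ref{s:results} states Theorems~\ref{t:laplace}--\ref{t:prescribe}. Section~\ref{s:paths} establishes the functional equations, and Section~\ref{s:laplace} solves them. Section~\ref{s:asymp} contains the asymptotic analysis. The boundary is identified in Section~\ref{s:martin}, and the generating sets are constructed in Section~\ref{s:prescribe}. Standard facts on lattice walks are collected in Appendix~\ref{s:app}.

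\subsection{Random walks in a tree of layers}\label{s:model}

Fix $d\ge7$ and $k\ge1$. Let $A_+=\Z^d$ and $A_-=\Z=\langle b\rangle$, of ranks $d_+=d$ and $d_-=1$. Let $\Sigma_\pm\subset A_\pm$ consist of the standard generators and their inverses. Put
\[
\Gamma=A_+*A_-,\qquad G=\Gamma\times\Z^k .
\]
The cosets of $A_\pm\times\Z^k$ are the \emph{layers}. Each \emph{interface} $\{v\}\times\Z^k$ lies in one layer of each sign. Every $v\in\Gamma\setminus\{e\}$ is a unique product of nontrivial \emph{syllables}, taken alternately in $A_+$ and $A_-$. Let $B_\pm$ be the set of those $v$ whose first syllable is in $A_\pm$. We write $|\cdot|$ for word length in $\Gamma$ and for the $\ell^1$ norm, and $|v|_\pm$ for the total length of the syllables of $v$ in $A_\pm$. Inside $A_\pm$ we often use additive notation.

\begin{defi}[Layered weight]
A layered weight is a function on $G$ of the form
\[
\mu=\delta_e\otimes\mu_0+\one_{\Sigma_+}\otimes\mu_++\one_{\Sigma_-}\otimes\mu_-
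\]
whose convolution norm on $\ell^2(G)$ is less than $1$. Here $\mu_0,\mu_+,\mu_-$ are nonzero, nonnegative, even, finitely supported functions on $\Z^k$, and $\mu_0$ is positive at the unit vectors.
\end{defi}

The main example is $\mu=r\one_S/|S|$ with $0<r<R$, where
\begin{equation}\label{e:S}
S=(\{e\}\times S_0)\cup(\Sigma_+\times S_+)\cup(\Sigma_-\times S_-),
\end{equation}
$S_0$ is the set of the $2k$ unit vectors, and $S_\pm\subset\Z^k$ are finite, symmetric and nonempty. The set $S$ is symmetric and generates $G$.

\subsection{Green's functions and functional equations}\label{s:green}

The Green's function and the Martin kernel are
\[
g_v(m)=\sum_{n\ge0}\mu^{*n}(v,m),\qquad
K\big((v,l),(v',m)\big)=\frac{g_{v^{-1}v'}(m-l)}{g_{v'}(m)} .
\]
The Martin boundary $\partial(G,\mu)$ is the set of pointwise limits of $K(\cdot,(v_n,m_n))$ as $(v_n,m_n)\to\infty$, with the topology of pointwise convergence.

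Paths start at $(e,0)$, and their steps have type $0$, $+$ or $-$. The weight of a path is the product of the values of $\mu$ at its steps. Its \emph{displacement} is its final $\Z^k$-coordinate.

\begin{defi}[Excursions and Laplace transforms]
Let $F_v(m)$ be the total weight of the paths of displacement $m$ that end at their first visit to $\{v\}\times\Z^k$. A \emph{$\pm$-excursion} starts with a step of type $\pm$ and ends at its first return to $\{e\}\times\Z^k$. Let $U_\pm(m)$ be the total weight of the $\pm$-excursions of displacement $m$. For a measure $W$ on $\Z^k$ and $x\in\R^k$, put $\hat W(x)=\sum_mW(m)e^{x\cdot m}$. We set
\[
p_0=\hat\mu_0,\quad p_\pm=\hat\mu_\pm,\quad \tau=p_-/p_+,\quad u_\pm=\hat U_\pm,\quad \phi=\hat g_e,
\]
\[
\phi_+(x,y)=\sum_{a\in A_+}\hat g_a(x)e^{y\cdot a},\qquad
\phi_-(x,z)=\sum_{a\in A_-}\hat g_a(x)e^{za}.
\]
The argument $x$ is omitted when it is clear.
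\end{defi}

Put $w_\pm=(1-p_0-u_\mp)/p_\pm$. The kernels of the two layers and of the interface are
\[
\gamma_+(x,y)=p_+\Big(2\sum_{i=1}^d\cosh y_i-w_+\Big),\quad
\gamma_-(x,z)=p_-(2\cosh z-w_-),\quad
\gamma(x)=p_0+u_++u_--1 .
\]
Let $N_n^\pm(a)$ be the number of nearest-neighbour paths of length $n$ from $0$ to $a$ in $A_\pm$, and let
\[
\cG^\pm_a(w)=\sum_{n\ge0}N^\pm_n(a)w^{-n-1},\qquad f_\pm=1/\cG_0^\pm .
\]
Thus $f_-(w)=\sqrt{w^2-4}$.

\begin{proposition}[Functional equations]\label{p:fe}
Suppose that $\phi(x)<\infty$. Then $\gamma(x)<0$, and for all real $y,z$ at which the kernels are negative,
\[
\gamma_+(x,y)\phi_+(x,y)=\gamma_-(x,z)\phi_-(x,z)=\gamma(x)\phi(x)=-1 .
\]
Moreover, $\hat g_a=\cG_a^\pm(w_\pm)/p_\pm$ for $a\in A_\pm$.
\end{proposition}

On $[2d,\infty)$ the function $f_+$ is positive, concave and $C^1$, with $f_+'>1$ (Lemma~\ref{l:lattice}). Since $t\mapsto\sqrt{t^2+4\tau^2}-t$ is decreasing and strictly convex, the function
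\[
T_\tau(w)=w+\sqrt{f_+(w)^2+4\tau^2}-f_+(w),\qquad w\ge2d,
\]
is strictly convex. Its derivative is
\begin{equation}\label{e:T'}
T_\tau'=1-(1-\theta)f_+',\qquad\text{where }\ \theta=f_+\big/\sqrt{f_+^2+4\tau^2}.
\end{equation}
As $\tau$ increases from $0$ to $\infty$, $T'_\tau(2d)$ decreases from $1$ to a negative limit. Let $\kappa=\kappa(d)>0$ be its zero. We define
\[
\rho(p,q)=p\min_{w\ge2d}T_{q/p}(w),\qquad \lambda=p_0+\rho(p_+,p_-),
\]
\[
D=\{x\in\R^k:\lambda(x)\le1\},\qquad E=\{x\in\partial D:\tau(x)\le\kappa\}.
\]

\subsection{Main results}\label{s:results}

\subsubsection{The Laplace transforms}

\begin{theo}[Explicit transforms]\label{t:laplace}
The set $D$ is a compact, symmetric, strictly convex neighbourhood of $0$, with boundary $\{\lambda=1\}$, and $\hat g_v(x)<\infty$ if and only if $x\in D$. For $x\in D$, the number $w_+$ is the largest root in $[2d,\infty)$ of $p_+T_\tau(w)=1-p_0$, and
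\begin{equation}\label{e:explicit}
1/\phi=p_+f_+(w_+)=p_-f_-(w_-),\qquad w_->2 .
\end{equation}
If $v$ has syllables $a_1,\dots,a_j$, then $\hat g_v=\phi\hat F_v=\phi\prod_i\hat F_{a_i}$, where $\hat F_a=f_\pm(w_\pm)\cG^\pm_a(w_\pm)$ for $a\in A_\pm$. All these functions are continuous on $D$ and smooth in its interior.

Finally, $w_+(x)=2d$ if and only if $x\in E$. If $x\in\partial D$ and $\tau(x)\ge\kappa$, then $T'_\tau(w_+)=0$.
\end{theo}

So on $E$ the transforms stop at the branching point of the layer $+$. On $\partial D\setminus E$ they stop at a branching point of the equation that couples the layers.

\subsubsection{Asymptotics of ratios of Green's functions}

For $x\in D$ put
\[
s(v,m)=|v|+|m|+2,\qquad I_x(v,m)=\log\frac{\hat g_v(x)}{g_v(m)e^{x\cdot m}}\ge0 .
\]
A sequence $(v_n,m_n)\to\infty$ \emph{has exponent $x$} if $I_{x_n}(v_n,m_n)=o(s(v_n,m_n))$ for some $x_n\to x$ in $D$. The exponent plays the role of the saddle point in the shared variable.

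A sequence $v_n\in\Gamma$ tends to an infinite word $\xi=a_1a_2\cdots$ of alternating syllables if, for each $j$, the first $j$ syllables of $v_n$ are eventually $a_1,\dots,a_j$. With $\sigma_j=a_1\cdots a_j$, we put
\[
h_{x,\xi}(v)=\hat F_{v^{-1}\sigma_j}/\hat F_{\sigma_j}\qquad\text{for all large }j .
\]
Given a coset $\mathsf A=\sigma A_\pm$, every $v\in\Gamma$ is uniquely $\sigma av'$ with $a\in A_\pm$ and $v'\notin B_\pm$. We say that $v_n=\sigma a_nv_n'$ tends to $(\mathsf A,\alpha)$ if $|a_n|\to\infty$ and $a_n/|a_n|\to\alpha$. From now on $y\in\R^{d_\pm}$ denotes the transverse variable for either sign. If $\gamma_\pm(x,y)=0$, let $h_{x,\mathsf A,y}$ be the multiple of
\[
\sigma av'\longmapsto e^{y\cdot a}\hat F_{v'}
\]
that equals $1$ at $e$. Let $y(x,\alpha)$ be the zero of $\gamma_\pm(x,\cdot)$ that maximises $y\cdot\alpha$. It is the unique zero with $(\sinh y_i)_i\in\R_{\ge0}\alpha$, and it is continuous in $(x,\alpha)$. By a diagonal argument, every sequence with $|v_n|\to\infty$ has a subsequence tending to some $\xi$ or some $(\mathsf A,\alpha)$.

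\begin{theo}[Asymptotics away from the interfaces]\label{t:away}
Every sequence tending to infinity in $G$ has a subsequence with an exponent. If $(v_n,m_n)$ has exponent $x$, then
\[
K\big((v,l),(v_n,m_n)\big)\longrightarrow
\begin{cases}
e^{x\cdot l}h_{x,\xi}(v)&\text{if }v_n\to\xi,\\
e^{x\cdot l}h_{x,\mathsf A,y(x,\alpha)}(v)&\text{if }v_n\to(\mathsf A,\alpha).
\end{cases}
\]
\end{theo}

For $m\in\R^k$ let $\|m\|_D=\max_{x\in D}x\cdot m$, and for $m\neq0$ let $x(m)\in\partial D$ be the maximiser. For $x\in\partial D$, with $\theta$ evaluated at $w_+$, define
\begin{equation}\label{e:H}
H_x(a)=
\begin{cases}
(1-\theta)\sum_{a'\in A_+}\hat F_{a-a'}\hat F_{a'}+T'_\tau(w_+)&\text{if }a\in A_+,\\[2pt]
\theta\sum_{a'\in A_-}\hat F_{a-a'}\hat F_{a'}&\text{if }a\in A_-.
\end{cases}
\end{equation}
We extend $H_x$ to $\Gamma$ by requiring that $H_x(v)/\hat F_v-1$ be additive over the syllables of $v$.

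\begin{theo}[Asymptotics along an interface]\label{t:along}
If $|m_n|\to\infty$ and $x(m_n)\to x$, then $g_v(m_n-l)/g_e(m_n)\to e^{x\cdot l}H_x(v)$ for all $(v,l)\in G$.
\end{theo}

\subsubsection{The Martin boundary and its dependence on $S$ and $r$}

Let $\cM$ be the set of all the functions $e^{x\cdot l}h_{x,\xi}(v)$ and $e^{x\cdot l}h_{x,\mathsf A,y}(v)$ with $x\in D$. For $\sigma\in\Gamma$, let $\cZ_\sigma$ be the set of the functions $e^{x\cdot l}H_x(\sigma^{-1}v)/H_x(\sigma^{-1})$ with $x\in\partial D$. Finally, let
\[
\cK=\{(x,y)\in D\times\R^d:\gamma_+(x,y)=0\}.
\]
This space is obtained from $D\times\Sph^{d-1}$ by collapsing the sphere above each point of $E$. We write $\widetilde H^*$ for reduced \v Cech cohomology with integer coefficients, with $\widetilde H^{-1}(\emptyset)=\Z$.

\begin{theo}[Full and minimal Martin boundaries]\label{t:martin}
We have
\[
\partial(G,\mu)=\cM\sqcup\bigsqcup_{\sigma\in\Gamma}\cZ_\sigma ,
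\]
and $\cM$ is the minimal Martin boundary. Each $\cZ_\sigma$ is open, closed and homeomorphic to $\Sph^{k-1}$. The connected components of $\cM$ are one copy of $D$ for each infinite word, two copies of $D$ for each coset of $A_-$, and one copy of $\cK$ for each coset of $A_+$. Furthermore,
\begin{equation}\label{e:cohom}
\widetilde H^{i+d}(\cK)\cong\widetilde H^i(E)\qquad(i\in\Z).
\end{equation}
The groups $\widetilde H^i(E)$ are determined by the homeomorphism type of $\partial(G,\mu)$, and also by that of $\cM$.
\end{theo}

A \emph{symmetric domain} of the round sphere $\Sph^{k-1}$ is a set $\{\Pi\le0\}$, where $\Pi$ is smooth and even and has $0$ as a regular value. It may be empty or the whole sphere. Put $R_0=(2d+2\kappa)/\rho(1,\kappa)$. Since $\rho(1,\kappa)\le T_\kappa(2d)<2d+2\kappa$, we have $R_0>1$.

\begin{theo}[Prescribing the boundary]\label{t:prescribe}
Let $r_1,\dots,r_J\in(0,R_0)$ be distinct, and let $X_1,\dots,X_J$ be symmetric domains of $\Sph^{k-1}$. There is a generating set $S$ of the form \eqref{e:S} such that, for every $j$, we have $r_j<R$ and the set $E$ of the weight $r_j\one_S/|S|$ is homeomorphic to $X_j$.
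\end{theo}

For $k=2$, a symmetric union of $2j$ disjoint arcs gives $\widetilde H^d(\cK)=\Z^{2j-1}$. This answers (Q1) and (Q2).

\begin{corollary}[Non-invariance and instability]
Let $G=(\Z^7*\Z)\times\Z^2$.
\begin{enumerate}[label=(\alph*)]
\item The simple random walks on the Cayley graphs of $G$ have infinitely many pairwise non-homeomorphic Martin boundaries.
\item For every $J$, there are a Cayley graph of $G$ and numbers $1<r_1<\dots<r_J<R$ whose $r_j$-Martin boundaries are pairwise non-homeomorphic.
\end{enumerate}
Both statements also hold for the minimal Martin boundaries.
\end{corollary}

For $k=1$ one already obtains two types, with $E=\emptyset$ and $E=\partial D$. For large $k$, one may take for $X_j$ a regular neighbourhood of any finite complex in a hemisphere, together with its antipodal image.

\section{Path decompositions and functional equations}\label{s:paths}

The letters $c,C$ denote positive constants that may change from line to line. Call $vv'$ a \emph{cut product} if every path from $e$ to $vv'$ in the standard Cayley graph of $\Gamma$ visits $v$. This holds if one factor is $e$, if the last syllable of $v$ and the first syllable of $v'$ have different types, or if $v,v'$ are powers of $b$ of the same sign. Splitting a path at its first visit to $v$, and using that convolution on $\Z^k$ is commutative, we obtain for cut products
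\begin{equation}\label{e:cut}
F_{vv'}=F_v*F_{v'},\qquad g_{vv'}=F_v*g_{v'}=F_{v'}*g_v .
\end{equation}
The automorphism that inverts every syllable preserves $\mu$. Hence \eqref{e:cut} gives $F_{v^{-1}}=F_v$ and $g_{v^{-1}}=g_v$. All these measures are even. Also $U_\pm=\sum_{a\in\Sigma_\pm}\mu_\pm*F_a$, so that
\begin{equation}\label{e:first}
\sum_{a\in\Sigma_\pm}\mu_\pm*g_{a^{-1}v}=U_\pm*g_v\qquad\text{if }v\notin B_\pm .
\end{equation}

A path ending in the layer $A_\pm\times\Z^k$ is a succession of steps in this layer and of $\mp$-excursions. A similar description holds for an interface. Therefore, with $\nu_\pm=\delta_0\otimes(\mu_0+U_\mp)+\one_{\Sigma_\pm}\otimes\mu_\pm$,
\begin{equation}\label{e:trace}
g_a(m)=\sum_{N\ge0}\nu_\pm^{*N}(a,m)\quad(a\in A_\pm),\qquad
g_e=\sum_{N\ge0}(\mu_0+U_++U_-)^{*N}.
\end{equation}
Let $M_n^\pm$ be the number of nearest-neighbour loops in $A_\pm$ that first return to $0$ at time $n$. The same decomposition, applied to an excursion, gives
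\begin{equation}\label{e:Psi}
U_\pm=\Psi^\pm(U_\mp),\qquad
\Psi^\pm(W)=\sum_{n\ge2}M_n^\pm\,\mu_\pm^{*n}*\Big(\sum_{j\ge0}(\mu_0+W)^{*j}\Big)^{*(n-1)}.
\end{equation}
Since $\mu_\pm^{*2}(0)>0$, this implies $cU_+\le U_-\le CU_+$.

We shall also use two general inequalities. Irreducibility gives Harnack's inequality: for fixed $(v_0,l)$, the ratio $g_{v_0v}(m-l)/g_v(m)$ is bounded above and below, uniformly in $(v,m)$. Splitting at the first visit to $(v,m)$ gives
\begin{equation}\label{e:super}
g_v(m+l)\ge g_v(m)g_e(l)/g_e(0).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:fe}]
By \eqref{e:trace}, $\phi$ and $\phi_\pm$ are geometric series with ratios $1+\gamma$ and $1+\gamma_\pm$. Grouping the terms of \eqref{e:trace} by their number $n$ of steps of type $\pm$ gives $\hat g_a=\sum_nN_n^\pm(a)p_\pm^n(1-p_0-u_\mp)^{-n-1}$, which is the last claim.
\end{proof}

\section{Proof of Theorem~\ref{t:laplace}: Laplace transforms and branching points}\label{s:laplace}

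Composing the two relations \eqref{e:Psi} gives
\begin{equation}\label{e:Phi}
U_\pm=\sum_{q\ge0}\Phi^\pm_q*U_\pm^{*q}
\end{equation}
with nonnegative measures $\Phi_q^\pm$. Let $L_\pm(w)=w-f_\pm(w)$ for $w\ge2d_\pm$, and $L_\pm(w)=\infty$ otherwise. By Lemma~\ref{l:lattice}(b), $\Psi^\pm$ acts on Laplace transforms by
\[
\Psi_x^\pm(u)=p_\pm L_\pm\big((1-p_0-u)/p_\pm\big).
\]
Put $\Phi_x^\pm=\Psi_x^\pm\circ\Psi_x^\mp$, so that $\Phi_x^\pm(u)=\sum_q\hat\Phi^\pm_q(x)u^q$. The iterates of $\Phi_x^\pm$ at $0$ count the excursions of bounded nesting depth. Hence $u_\pm(x)$ is the least $u\in[0,\infty]$ with $\Phi_x^\pm(u)\le u$.

\begin{lemma}[The fixed-point inequality]\label{l:fixed}
Let $u\in[0,\infty)$ and $w=(1-p_0-u)/p_+$.
\begin{enumerate}[label=(\alph*)]
\item We have $\Phi_x^-(u)\le u$ if and only if $w\ge2d$ and $p_+T_\tau(w)\le1-p_0$.
\item If $\lambda(x)=1$ and $u\ne u_\pm(x)$, then $\Phi^\pm_x(u)>u$.
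\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $w<2d$, then $\Phi_x^-(u)=\infty$. Otherwise put $t=p_+f_+(w)>0$. Then $1-p_0-\Psi_x^+(u)=u+t$, and
\[
\Phi_x^-(u)=u+t-\sqrt{(u+t)^2-4p_-^2},
\]
with the value $\infty$ if $u+t<2p_-$. So $\Phi_x^-(u)\le u$ means $u+t\ge\sqrt{t^2+4p_-^2}$, which is the stated inequality.

(b) Since $T_\tau(w)>w$, every $w\ge2d$ with $p_+T_\tau(w)\le1-p_0$ comes from some $u>0$. If $\lambda(x)=1$, there is exactly one such $w$, by strict convexity. This proves the claim for the sign $-$. Suppose now that $\Phi^+_x(u)\le u$. Then $u'=\Psi_x^-(u)$ is finite and $\Phi_x^-(u')\le u'$. Hence $\Psi_x^-(u)=u_-=\Psi_x^-(u_+)$. As $\Psi_x^-$ is strictly increasing where it is finite, $u=u_+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:laplace}]
By Lemma~\ref{l:fixed}(a), $u_-$ is finite if and only if $\lambda\le1$, and $w_+$ is then the largest root. In that case $-\gamma=p_+f_+(w_+)>0$, so $\phi<\infty$ by \eqref{e:trace}. The formulas follow from Proposition~\ref{p:fe} and \eqref{e:cut}. If $u_-=\infty$, all the $\hat g_v$ are infinite.

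This computation is valid for arbitrary numbers $p_0\ge0$ and $p_\pm>0$. It shows that the Green series of $p\one_{\Sigma_+}+q\one_{\Sigma_-}$ on $\Gamma$ has radius of convergence $1/\rho(p,q)$. By \cite{Kesten}, $\rho(p,q)$ is therefore the convolution norm of this function. So $\rho$ is convex and nondecreasing in each variable. Since $p_0$ is strictly convex and tends to infinity, so does the even function $\lambda$. The number $\lambda(0)$ is the norm of the projection of $\mu$ to $\Gamma$. It equals the norm of $\mu$, because $\Z^k$ is amenable \cite{Kesten}. Thus $\lambda(0)<1$, and the properties of $D$ follow.

The root $w_+$ is the only root at which $T'_\tau\ge0$, so it is continuous on $D$. If $\lambda<1$, then $w_+>2d$ and $T'_\tau(w_+)>0$, and the implicit function theorem gives smoothness. If $\lambda=1$, then $w_+$ is the minimiser of $T_\tau$. This minimiser is $2d$ exactly when $\tau\le\kappa$, and it is a critical point when $\tau\ge\kappa$.
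\end{proof}

\section{Proofs of Theorems~\ref{t:away} and~\ref{t:along}: limits of the Martin kernel}\label{s:asymp}

Replacing $\mu$ by $(\delta_{(e,0)}+\mu)/2$ doubles $g$ and leaves $K$, $F_v$, $D$, $\tau$, $w_\pm$ and $I_x$ unchanged. We may therefore assume in this section that $\mu_0(0)>0$.

For $x\in D$, let $\P_v^x$ be the law on paths ending in $\{v\}\times\Z^k$ that gives a path of displacement $m$ a probability proportional to its weight times $e^{x\cdot m}$. Under $\P^x_v$, the displacement equals $m$ with probability $e^{-I_x(v,m)}$. Theorem~\ref{t:laplace} gives $\hat F_v\le1$. Together with the weight of a single path, this yields, uniformly on $D$,
\begin{equation}\label{e:crude}
c^{|v|}\le\hat F_v\le1,\qquad I_x(v,m)\le Cs(v,m).
\end{equation}

\subsection{Lemmas for the shared variable}

\begin{lemma}[Gradient estimate]\label{l:grad}
There is $C$ such that, for all $x\in D$, $(v,m)\in G$ and $l\in\Z^k$,
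\[
g_v(m-l)\le g_v(m)\,e^{x\cdot l+C|l|\eta},\qquad\text{where }\ \eta=\eta_x(v,m)=\sqrt{\frac{I_x(v,m)+\log s(v,m)}{s(v,m)}} .
\]
\end{lemma}

\begin{proof}
Write $I=I_x(v,m)$ and $s=s(v,m)$. We first show that, for every unit vector $\iota$,
\begin{equation}\label{e:onestep}
I_x(v,m-\iota)\le I+C\eta .
\end{equation}
By Harnack's inequality we may assume that $\eta$ is small, and so that $s$ is large. Let $N_0$ and $N_1$ be the numbers of steps equal to $(e,0)$ and $(e,\iota)$. Let $\mathcal B$ be the event that the displacement is $m$. Replacing a marked step $(e,\iota)$ by a marked step $(e,0)$ is a bijection between marked paths. Hence
\begin{equation}\label{e:switch}
\frac{g_v(m-\iota)}{g_v(m)}\ge\frac{\mu_0(0)}{\mu_0(\iota)}\,\E^x_v\Big[\frac{N_1}{N_0+1}\,\Big|\,\mathcal B\Big].
\end{equation}
On $\mathcal B$ there are at least $cs$ steps different from $(e,0)$. Given these steps, the numbers of steps $(e,0)$ in the gaps between them are independent geometric variables of ratio $\mu_0(0)$. Thus $\P^x_v(N_0<cs\mid\mathcal B)\le e^{-cs}$ for a small $c$.

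Given $N=N_0+N_1$, the variable $N_1$ is binomial under $\P_v^x$. Its parameter $\pi$ satisfies $\pi/(1-\pi)=\mu_0(\iota)e^{x\cdot\iota}/\mu_0(0)$. For $C$ large, Hoeffding's inequality gives
\[
\P^x_v\big(N\ge cs,\ |N_1/N-\pi|>C\eta\big)\le2e^{-s\eta^2}=\tfrac2s\,\P_v^x(\mathcal B).
\]
So the right-hand side of \eqref{e:switch} is at least $(1-C\eta)e^{x\cdot\iota}$. This proves \eqref{e:onestep}.

The lemma is equivalent to $I\le I_x(v,m-l)+C|l|\eta$. If $|l|>s/2$, this holds because $I\le C\sqrt{Is}\le Cs\eta$ by \eqref{e:crude}. Otherwise, join $m$ to $m-l$ by a lattice geodesic $(m_j)$, and let $j_0$ be the last index with $I_x(v,m_{j_0})\ge I$. For $j>j_0$ we have $\eta_x(v,m_j)\le C\eta$. Hence \eqref{e:onestep} gives $I_x(v,m_{j-1})\le I_x(v,m_j)+C\eta$, and we sum over $j>j_0$.
\end{proof}

Suppose that $(v_n,m_n)$ has exponent $x$. By Harnack's inequality, so does $(v_0v_n,m_n-l)$ for fixed $(v_0,l)$. Applying Lemma~\ref{l:grad} at $m_n$ and at $m_n-l$, we get
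\begin{equation}\label{e:ratio}
g_{v_0v_n}(m_n-l)/g_{v_0v_n}(m_n)\longrightarrow e^{x\cdot l}.
\end{equation}
Every subsequential limit of the Martin kernel is therefore of the form $e^{x\cdot l}h(v)$. Here $h(e)=1$, and $h$ is positive and \emph{$x$-harmonic}, meaning that
\[
(1-p_0)h(v)=p_+\sum_{a\in\Sigma_+}h(va)+p_-\sum_{a\in\Sigma_-}h(va).
\]

\begin{lemma}[Existence of exponents]\label{l:exponent}
We have $\log g_e(m)=-\|m\|_D+o(|m|)$. Every sequence tending to infinity in $G$ has a subsequence with an exponent.
\end{lemma}

\begin{proof}
By \eqref{e:super} and the subadditive lemma on $\Z^k$, there is a seminorm $\mathcal N$ with $\log g_e(m)=-\mathcal N(m)+o(|m|)$. Since $\phi$ is finite on $D$, we have $\mathcal N\ge\|\cdot\|_D$. Since $\phi$ is finite on the open dual ball of $\mathcal N$, this ball lies in $D$. Hence $\mathcal N=\|\cdot\|_D$.

Now let $(v_n,m_n)\to\infty$ and $s_n=s(v_n,m_n)$. Let $\Omega$ be the compactification of $A_+\setminus\{0\}$ by directions, together with an isolated point $b$. For $x$ in the interior of $D$, put $\ell_a(x)=|a|^{-1}\log\hat F_a(x)$ if $a\in A_+\setminus\{0\}$ or $a=b$, and $\ell_\alpha(x)=-y(x,\alpha)\cdot\alpha$ if $\alpha$ is a direction. By Lemma~\ref{l:lattice}(c), $\omega\mapsto\ell_\omega(x)$ is continuous on $\Omega$. The functions $\ell_\omega$ are thus convex, even and, by \eqref{e:crude}, uniformly bounded. They are differentiable because $w_\pm>2d_\pm$ is smooth.

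By Theorem~\ref{t:laplace}, $s_n^{-1}\log\hat F_{v_n}=\int\ell_\omega\,d\pi_n(\omega)$ for a measure $\pi_n$ of mass at most $1$. Pass to a subsequence along which $\pi_n\to\pi$ weakly and $m_n/s_n\to\zeta$. In the interior of $D$,
\[
s_n^{-1}\log\hat g_{v_n}\longrightarrow\Lambda=\int\ell_\omega\,d\pi(\omega).
\]
The function $\Lambda$ is convex and even. It is differentiable by dominated convergence.

Fix $\epsilon\in(0,1)$. Let $x_\epsilon$ maximise $x\cdot\zeta-\Lambda(x)$ on $(1-\epsilon)D$, and let $\zeta'=\zeta-\nabla\Lambda(x_\epsilon)$. Then $x_\epsilon$ maximises $x\cdot\zeta'$ on $(1-\epsilon)D$. Since $x\cdot\nabla\Lambda(x)\ge0$,
\[
(1-\epsilon)\|\zeta'\|_D=x_\epsilon\cdot\zeta'\le\|\zeta\|_D .
\]
By Chernoff's bound and the differentiability of $\Lambda$, the displacement divided by $s_n$ tends to $\nabla\Lambda(x_\epsilon)$ in $\P^{x_\epsilon}_{v_n}$-probability. So there are $m_n'$ with $m_n'/s_n\to\nabla\Lambda(x_\epsilon)$ and $I_{x_\epsilon}(v_n,m_n')=O(\log s_n)$. Using \eqref{e:super} with $l=m_n-m_n'$ and the first claim, we obtain
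\[
\limsup_n\frac{I_{x_\epsilon}(v_n,m_n)}{s_n}\le\|\zeta'\|_D-x_\epsilon\cdot\zeta'\le\frac{\epsilon}{1-\epsilon}\|\zeta\|_D .
\]
Let $\epsilon$ tend to $0$ slowly with $n$, and extract a subsequence along which $x_\epsilon$ converges.
\end{proof}

\subsection{Lemmas for sequences that leave every interface}

Let $h$ be positive and $x$-harmonic. Its \emph{fluxes} at $\sigma\in\Gamma$ are
\[
c_\pm(\sigma)=p_\pm\sum_{a\in\Sigma_\pm}\big(h(\sigma a)-h(\sigma)\hat F_a\big)=p_\pm\sum_{a\in\Sigma_\pm}h(\sigma a)-u_\pm h(\sigma).
\]

\begin{lemma}[Fluxes]\label{l:flux}
We have $h(\sigma v)\ge h(\sigma)\hat F_v$ for all $v$. The fluxes are nonnegative, and $c_+(\sigma)+c_-(\sigma)=h(\sigma)/\phi$. If $c_\pm(\sigma)=0$, then $h(\sigma v)=h(\sigma)\hat F_v$ for all $v\in B_\pm$.
\end{lemma}

\begin{proof}
For the inequality, iterate the harmonic equation from $\sigma v$ and stop at $\sigma$. The sum of the fluxes is $-\gamma h(\sigma)=h(\sigma)/\phi$. The function $v\mapsto h(\sigma v)-h(\sigma)\hat F_v$ is nonnegative and $x$-harmonic off $e$. Each connected component of $B_\pm$ meets $\Sigma_\pm$, so the last claim follows from the minimum principle.
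\end{proof}

\begin{lemma}[No mass is lost in long excursions]\label{l:tame}
Let $(v_n,m_n)$ have exponent $x$, with $|v_n|\to\infty$. Put $\psi_n(W)=(W*g_{v_n})(m_n)/g_{v_n}(m_n)$. Then $\psi_n(U_+)\to u_+(x)$ and $\psi_n(U_-)\to u_-(x)$. If $|v_n|_\pm\to\infty$, then also $\psi_n((\mu_0+U_\mp)^{*q})\to(p_0+u_\mp)^q$ for every $q$.
\end{lemma}

\begin{proof}
If $x$ is interior to $D$, all the claims follow from \eqref{e:ratio} by dominated convergence, the domination being given by Lemma~\ref{l:grad}.

Let $x\in\partial D$. Passing to subsequences, we may assume that $t_n=|v_n|_\pm\to\infty$ for one of the signs. Write $V=\mu_0+U_\mp=W_0+\dots+W_J$, where $W_0=U_\mp$ and $W_1,\dots,W_J$ are the atoms of $\mu_0$. Let $\overline V=\sum_{j\ge0}V^{*j}$. For $a\in A_\pm$, the measure $F_a$ is a nonnegative combination of the powers $(\mu_\pm*\overline V)^{*i}$ with $i\ge|a|$. By \eqref{e:cut}, there is thus a nonnegative measure $Q_n$ such that
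\[
g_{v_n}=Q_n*\overline V^{*t_n}=\sum_{\mathbf j}\frac{N!}{(t_n-1)!\,j_0!\cdots j_J!}\;Q_n*W^{*\mathbf j}.
\]
Here $\mathbf j=(j_0,\dots,j_J)$, $N=t_n-1+\sum_ij_i$ and $W^{*\mathbf j}=W_0^{*j_0}*\dots*W_J^{*j_J}$.

Choose $\mathbf j$ at random, with probability proportional to its contribution to $g_{v_n}(m_n)$. Writing $(j)_q$ for the falling factorial and shifting the summation index, we find, for fixed $\mathbf q$ and large $n$,
\[
\psi_n(W^{*\mathbf q})=\E\Big[\frac{\prod_i(j_i)_{q_i}}{(N)_{q_0+\dots+q_J}}\Big]=\E\Big[\prod_i(j_i/N)^{q_i}\Big]+O(1/t_n).
\]
Along a subsequence, $\mathbf j/N$ converges in law to some $(Y_0,\dots,Y_J)\in[0,1]^{J+1}$. For $i\ge1$, \eqref{e:ratio} gives $\E Y_i^q=\hat W_i(x)^q$ for all $q$, so $Y_i=\hat W_i(x)$ almost surely. The atoms of $\mu_0$ include all unit vectors. Hence $\psi_n(\delta_l*U_\mp^{*q})\to e^{x\cdot l}\,\E Y_0^q$ for all $l$ and $q$.

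Apply $\psi_n$ to \eqref{e:Phi} and use Fatou's lemma. This gives $\E Y_0\ge\E\,\Phi_x^\mp(Y_0)$. By Lemma~\ref{l:fixed}(b), $Y_0=u_\mp$ almost surely. This proves the claims about $U_\mp$ and $V^{*q}$. Finally $U_\pm\le CU_\mp$, and Fatou's lemma, applied to both $U_\pm$ and $CU_\mp-U_\pm$, gives $\psi_n(U_\pm)\to u_\pm$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:away}]
The first claim is in Lemma~\ref{l:exponent}. Let $e^{x\cdot l}h(v)$ be a subsequential limit of the Martin kernel. Applying \eqref{e:first} and Lemma~\ref{l:tame} to $(\sigma^{-1}v_n,m_n)$, we see that
\begin{equation}\label{e:zero}
c_\pm(\sigma)=0\quad\text{if }v_n\notin\sigma B_\pm\text{ for all large }n .
\end{equation}

Suppose that $v_n\to\xi$, and fix $v$. For $j$ large, $v$ and $e$ lie in the one of the two sets $\sigma_jB_\pm$ that eventually does not contain $v_n$. By Lemma~\ref{l:flux}, $h(v)=h(\sigma_j)\hat F_{v^{-1}\sigma_j}$ and $1=h(\sigma_j)\hat F_{\sigma_j}$. So $h=h_{x,\xi}$.

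Suppose that $v_n\to(\mathsf A,\alpha)$. After a translation, $\mathsf A=A_\pm$ and $v_n=a_nv_n'$. By \eqref{e:zero} and Lemma~\ref{l:flux}, $h(av')=h(a)\hat F_{v'}$ for $a\in A_\pm$ and $v'\notin B_\pm$. It remains to find $h$ on $A_\pm$.

Expand $g_{v_n}=F_{v_n'}*g_{a_n}$ by \eqref{e:trace}. The terms are indexed by the words with sum $a_n$ in the alphabet $\Sigma_\pm\cup\{0\}$. A letter of $\Sigma_\pm$ contributes a factor $\mu_\pm$, and the letter $0$ a factor $\mu_0+U_\mp$. Choose a word with probability proportional to its contribution to $g_{v_n}(m_n)$. Its length is at least $|a_n|$, and its law is invariant under permutations of the letters. Along a subsequence, the letter frequencies converge in law to a random probability vector $(\pi_a)$. The probability that the word begins with given letters $a^1,\dots,a^q$ then tends to $\E[\pi_{a^1}\cdots\pi_{a^q}]$.

If these letters are in $\Sigma_\pm$ and have sum $a$, this probability equals $(\mu_\pm^{*q}*g_{a^{-1}v_n})(m_n)/g_{v_n}(m_n)$. If they are all $0$, it equals $\psi_n((\mu_0+U_\mp)^{*q})$. Therefore
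\begin{equation}\label{e:freq}
\E[\pi_{a^1}\cdots\pi_{a^q}]=p_\pm^q\,h(a^1+\dots+a^q)\quad(a^i\in\Sigma_\pm),\qquad \E\pi_0^q=(p_0+u_\mp)^q .
\end{equation}
It follows that, almost surely, $\pi_0=p_0+u_\mp$ and $\pi_a\pi_{-a}=p_\pm^2$ for $a\in\Sigma_\pm$. So $\pi_a=p_\pm e^{y\cdot a}$ for a random vector $y$. The frequencies add up to $1$, which says that $\gamma_\pm(x,y)=0$. The letters add up to $a_n$, which gives $\sum_a\pi_aa\in\R_{\ge0}\alpha$ in the limit. Hence $y=y(x,\alpha)$ almost surely, and \eqref{e:freq} gives $h(a)=e^{y(x,\alpha)\cdot a}$.
\end{proof}

\subsection{A lemma for sequences that follow an interface}

The next lemma is the only place where we need $d\ge7$ rather than $d\ge5$.

\begin{lemma}[Only one loop is long]\label{l:jump}
Suppose that $|m_n|\to\infty$, $x(m_n)\to x$ and $\tau(x)<\kappa$. Then
\[
\lim_{M\to\infty}\limsup_{n\to\infty}\frac1{g_e(m_n)}\sum_{l:\,M<|l|\le|m_n-l|}g_e(l)g_e(m_n-l)=0 .
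\]
\end{lemma}

\begin{proof}
Fix a non-integer $\beta$ with $d/3<\beta<d/2-1$; in particular $\beta>2$. Let $\mathcal V$ be a compact neighbourhood of $x$ in $\partial D$ on which $\tau<\kappa$. All estimates are uniform in $x'\in\mathcal V$.

\textbf{Step 1: length of a loop.} Let $\mathsf N$ be the number of steps under $\P_e^{x'}$. Theorem~\ref{t:laplace}, applied to $t\mu$ with $t\in[1/2,1]$, gives
\[
\phi(x')\,\E_e^{x'}[t^{\mathsf N}]=\frac1{tp_+f_+(w(t))},\qquad T_\tau(w(t))=\frac{1/t-p_0}{p_+}.
\]
By Lemma~\ref{l:lattice}(a), $f_+$ and $T_\tau$ belong to the H\"older class $C^\beta$ on bounded subsets of $[2d,\infty)$. Also $T'_\tau\ge T'_\tau(2d)\ge c$. So the generating function of $\mathsf N$ is bounded in $C^\beta([1/2,1])$. With $j=\lfloor\beta\rfloor$, the H\"older bound for its $j$-th derivative at $1$ reads
\[
\E_e^{x'}\big[(\mathsf N)_j(1-t^{\mathsf N-j})\big]\le C(1-t)^{\beta-j}.
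\]
Taking $t=1-1/M$, we obtain $\P_e^{x'}(\mathsf N\ge M)\le CM^{-\beta}$.

\textbf{Step 2: upper bounds.} We claim that
\begin{equation}\label{e:upper}
\sum_{|l|>M}g_e(l)e^{x'\cdot l}\le CM^{-\beta},\qquad g_e(l)e^{x'\cdot l}\le C|l|^{-\beta-k/2}.
\end{equation}
The first bound holds because the displacement is at most $C\mathsf N$. For the second, let $\mathsf N_0$ be the number of steps of type $0$. Given the other steps, the numbers of steps of type $0$ in the gaps are independent geometric variables of ratio $p_0(x')$. So $\P^{x'}_e(\mathsf N\ge M,\ \mathsf N_0<cM)\le Ce^{-cM}$. Given the projection of the path to $\Gamma$, the increments in $\Z^k$ are independent, and $\mathsf N_0$ of them have the law $\mu_0(l)e^{x'\cdot l}/p_0$. By Lemma~\ref{l:llt}, each displacement then has conditional probability at most $C\mathsf N_0^{-k/2}$. The second bound follows on taking $M=c|l|$.

\textbf{Step 3: lower bound.} We show that, for large $n$,
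\begin{equation}\label{e:lower}
g_e(m_n)e^{\|m_n\|_D}\ge c|m_n|^{-(d+k)/2}.
\end{equation}
For $x''\in D$, the total mass of $\nu_+(a,l)e^{x''\cdot l}$ is $1-p_+(x'')(w_+(x'')-2d)$. It is at most $1$, with equality exactly on $E$. In particular $\widetilde\nu(a,l)=\nu_+(a,l)e^{x'\cdot l}$ is a probability measure on $\Z^{d+k}$. By \eqref{e:upper} and $U_-\le g_e$, it has a uniformly bounded moment of some order greater than $2$. Its mean $(0,\zeta(x'))$ is therefore continuous in $x'$. By Jensen's inequality, $(x''-x')\cdot\zeta(x')\le0$ for $x''\in D$, with strict inequality at $x''=0$. So $\zeta$ is a continuous field of nonzero outer normals on $\mathcal V$.

The subdifferential of a finite convex function at a point is the closed convex hull of the limits of its gradients at nearby points \cite[Theorem 25.6]{Rock}. Applied to the gauge of $D$, this shows that the normal cone is $\R_{\ge0}\zeta(x')$ for $x'$ in the relative interior of $\mathcal V$. Taking $x'=x(m_n)$, we get $m_n=t\zeta(x')$ with $t\asymp|m_n|$. By \eqref{e:trace}, $g_e(m_n)e^{x'\cdot m_n}\ge\widetilde\nu^{*\lfloor t\rfloor}(0,m_n)$. Lemma~\ref{l:llt} now gives \eqref{e:lower}.

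\textbf{Step 4: conclusion.} Let $x'=x(m_n)$ and $M_n=(|m_n|/\log|m_n|)^{1/2}$. By \eqref{e:lower}, $\eta_{x'}(e,m_n)\le C/M_n$. By Lemma~\ref{l:grad} and \eqref{e:upper}, the terms with $M<|l|\le M_n$ contribute at most $CM^{-\beta}$. In the other terms $|m_n-l|\ge|m_n|/2$. By \eqref{e:upper} and \eqref{e:lower}, they contribute at most $CM_n^{-\beta}|m_n|^{d/2-\beta}$. This tends to $0$ because $3\beta>d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:along}]
By Lemma~\ref{l:exponent}, $(e,m_n)$ has exponent $x$. By \eqref{e:ratio}, it suffices to identify a subsequential limit $h(v)=\lim g_v(m_n)/g_e(m_n)$. Since $g_v=g_{v^{-1}}$, the function $h$ is $x$-harmonic. Put $\Delta(v)=h(v)/\hat F_v-1\ge0$ and $c_\pm=c_\pm(e)$.

Let $vv'$ be a cut product, and let $F^M_v$ be the restriction of $F_v$ to $\{|l|\le M\}$. Expand $(F_v-F_v^M)*(F_{v'}-F_{v'}^M)*g_e\ge0$ using \eqref{e:cut}, evaluate at $m_n$, and divide by $g_e(m_n)$. Letting $n$ and then $M$ tend to infinity, we get
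\begin{equation}\label{e:superadd}
\Delta(vv')\ge\Delta(v)+\Delta(v').
\end{equation}
Hence, for $a\in A_\pm$,
\begin{equation}\label{e:source}
c_\mp(a)=p_\mp\sum_{a'\in\Sigma_\mp}\hat F_a\hat F_{a'}\big(\Delta(aa')-\Delta(a)\big)\ge\hat F_a\,c_\mp .
\end{equation}
On $A_\pm$, harmonicity reads $w_\pm h(a)-\sum_{a'\in\Sigma_\pm}h(a+a')=c_\mp(a)/p_\pm$. The Riesz decomposition on $A_\pm$ is therefore
\begin{equation}\label{e:riesz}
h(a)=\phi\sum_{a'\in A_\pm}\hat F_{a-a'}\,c_\mp(a')+h^\pm_\infty(a),
\end{equation}
where $h_\infty^\pm\ge0$ solves the homogeneous equation. By Lemma~\ref{l:lattice}(a), $\sum_{a\in A_\pm}\hat F_a^2=f'_\pm(w_\pm)$. By \eqref{e:explicit}, $f_-'(w_-)=1/\theta$. Evaluating \eqref{e:riesz} at $0$ and using Lemma~\ref{l:flux}, we obtain
\begin{equation}\label{e:three}
\phi c_+\le\theta,\qquad \phi c_-\le1/f_+'(w_+),\qquad \phi c_++\phi c_-=1 .
\end{equation}

\emph{Case $\tau(x)\ge\kappa$.} Here $T'_\tau(w_+)=0$, which by \eqref{e:T'} means $\theta+1/f_+'(w_+)=1$. So the inequalities in \eqref{e:three} are equalities. This forces $h_\infty^\pm(0)=0$, hence $h_\infty^\pm=0$, and it forces equality in \eqref{e:source}. Then \eqref{e:riesz} becomes \eqref{e:H}. For $a\in A_\pm$, consider on $B_\mp\cup\{e\}$ the function
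\[
v\longmapsto h(av)/\hat F_a-h(v)-\Delta(a)\hat F_v=\hat F_v\big(\Delta(av)-\Delta(a)-\Delta(v)\big).
\]
It is nonnegative, it is $x$-harmonic on $B_\mp$, and it vanishes on $\Sigma_\mp$ by the equality in \eqref{e:source}. So it vanishes identically. Thus $\Delta$ is additive over syllables, and $h=H_x$.

\emph{Case $\tau(x)<\kappa$.} By Lemma~\ref{l:jump} and Harnack's inequality, for all $v,v'$,
\[
(g_v*g_{v'})(m_n)/g_e(m_n)\longrightarrow\hat g_v\,h(v')+\hat g_{v'}\,h(v).
\]
For cut products, $g_{vv'}*g_e=g_v*g_{v'}$. It follows that \eqref{e:superadd} and \eqref{e:source} are equalities. In particular $h(b^j)=\hat F_b^{|j|}(1+|j|\Delta(b))$, which is bounded. Since $w_->2$, the maximum principle gives $h^-_\infty=0$. Hence $\phi c_+=\theta$ and $\phi c_-=1-\theta$. Since $w_+=2d$, the function $h_\infty^+$ is nonnegative and harmonic for the simple random walk on $\Z^d$, so it is constant. Its value at $0$ is $1-(1-\theta)f'_+(w_+)=T'_\tau(w_+)$. Again $h=H_x$.
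\end{proof}

\section{Proof of Theorem~\ref{t:martin}: topology of the Martin boundary}\label{s:martin}

\begin{lemma}[The functions $H_x$]\label{l:H}
The functions in $\cZ_\sigma$ are not minimal, and both their fluxes at $\sigma$ are positive. The sets $\cZ_\sigma$ are pairwise disjoint and homeomorphic to $\partial D$.
\end{lemma}

\begin{proof}
For the first sentence we may take $\sigma=e$. In the proof of Theorem~\ref{t:along} we found $c_+=\theta/\phi$ and $c_-=(1-\theta)/\phi$. The two functions
\[
v\longmapsto\big(H_x(v)-\hat F_v\big)\one_{B_\pm}(v)+c_\pm\,\hat g_v
\]
are positive and $x$-harmonic, and their sum is $H_x$. Each has a vanishing flux at $e$, so neither is proportional to $H_x$.

By the minimum principle and the symmetry $H_x(b)=H_x(b^{-1})$, the function $\Delta=H_x/\hat F-1$ is positive off $e$. If two of the sets $\cZ_\sigma$ met, we would have $H_x(v_0v)=H_x(v_0)H_x(v)$ for some $x$, some $v_0\ne e$ and all $v$. Take for $v$ a syllable whose type differs from that of the last syllable of $v_0$. Additivity gives $\Delta(v_0)\Delta(v)=0$, a contradiction.

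Finally, $H_x$ is continuous in $x$ by Lemma~\ref{l:lattice}(a), and $x$ can be read from the factor $e^{x\cdot l}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:martin}]
\textbf{Step 1: the boundary as a set.} Let $\cM'$ be the set of limits of the Martin kernel along sequences with $|v_n|\to\infty$. It is closed by a diagonal argument, and $\cM'\subset\cM$ by Theorem~\ref{t:away}. Conversely, let $v_n$ tend to $\xi$ or to $(\mathsf A,\alpha)$, and let $x$ be interior to $D$. By \eqref{e:crude} and Chernoff's bound, the displacement is $O(|v_n|)$ with $\P^x_{v_n}$-probability at least $1/2$. So there are $m_n$ with $I_x(v_n,m_n)=O(\log|v_n|)$, and $(v_n,m_n)$ has exponent $x$. By Theorem~\ref{t:away} and continuity in $x$, we get $\cM'=\cM$.

Every $x\in\partial D$ is the limit of $x(m_n)$ for a sequence $m_n\to\infty$ whose direction tends to an outer normal at $x$. By Theorem~\ref{t:along}, the limits along sequences with $v_n=\sigma$ therefore form $\cZ_\sigma$. By \eqref{e:zero} and Lemma~\ref{l:flux}, an element of $\cM$ has exactly one nonzero flux at each point. With Lemma~\ref{l:H}, this gives the disjoint union. If $|\sigma_n|\to\infty$, every limit of points of $\cZ_{\sigma_n}$ lies in $\cM'$. So the complement of $\cZ_\sigma$ is closed.

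\textbf{Step 2: components.} The fluxes are continuous on $\cM$, so the sign of the nonzero flux at $\sigma$ is locally constant. Consider the Bass--Serre tree of $\Gamma$, in which the edge $\sigma$ joins the vertices $\sigma A_+$ and $\sigma A_-$. Infinite words are its ends. By \eqref{e:zero}, the sign at $\sigma$ tells on which side of this edge the end $\xi$ or the vertex $\mathsf A$ lies. These signs determine $\xi$ or $\mathsf A$, which is thus constant on each component of $\cM$.

For fixed $\xi$, the parameter $x$ embeds $D$ in $\cM$. For fixed $\mathsf A=\sigma A_\pm$, the parameter $(x,y)$ embeds the compact set $\{\gamma_\pm=0\}$. For the sign $-$, this set consists of two copies of $D$, because $w_->2$. For the sign $+$ it is $\cK$, which is connected as a continuous image of $D\times\Sph^{d-1}$.

\textbf{Step 3: minimality.} Every positive harmonic function is the integral of a measure carried by the minimal boundary \cite[\S24]{Wbook}. By Lemma~\ref{l:H}, the minimal boundary lies in $\cM$. Represent an element of $\cM$ in this way. An exponential on a lattice is not a nontrivial mixture of exponentials, so almost every function in the integral has the same $x$. Fluxes are linear and nonnegative, so almost every function has the same signs, and hence the same $\xi$ or $\mathsf A$. In the second case, restriction to $\mathsf A$ shows that it also has the same $y$. The measure is thus a point mass, and the element is minimal.

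\textbf{Step 4: cohomology.} The compact set $\mathcal C=\{(x,y)\in D\times\R^d:\gamma_+(x,y)\le0\}$ retracts by deformation onto $D\times\{0\}$, so it is contractible. By Theorem~\ref{t:laplace} and radial rescaling in $y$, the set $\mathcal C\setminus\cK$ is homeomorphic to $(D\setminus E)\times\R^d$. The long exact sequences of the compact pairs $(\mathcal C,\cK)$ and $(D,E)$ give
\[
\widetilde H^{i+d}(\cK)\cong H_c^{i+d+1}\big((D\setminus E)\times\R^d\big)\cong H_c^{i+1}(D\setminus E)\cong\widetilde H^i(E).
\]
This is \eqref{e:cohom}. The space $\cK$ contains a manifold of dimension $d+k-1$, whereas all other components have dimension at most $k$. So the homeomorphism type of $\cK$ is determined by that of $\partial(G,\mu)$, and by that of $\cM$.
\end{proof}

\section{Proof of Theorem~\ref{t:prescribe}: construction of the generating sets}\label{s:prescribe}

We start from a radial model in $\R^k$ in which the two branching points coincide everywhere, that is, $\tau\equiv\kappa$. We then perturb it, and finally discretise it. Let $\mathfrak m$ be the uniform probability measure on the Euclidean unit ball. Its Laplace transform $\hat{\mathfrak m}$ is radial, equals $1$ at $0$, has positive radial derivative elsewhere, and tends to infinity.

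\begin{lemma}[Two approximations]\label{l:approx}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item On every closed ball centred at $0$, the functions $\hat{\chi\mathfrak m}$, with $\chi$ bounded, measurable and even, are $C^1$-dense among the smooth even functions.
\item Let $\mathfrak n$ be a nonzero, finite, positive, even measure on the unit ball. There are finite symmetric sets $P_n\subset\Z^k$ with $n^{-1}\sum_{l\in P_n}e^{x\cdot l/n^2}\to\hat{\mathfrak n}(x)$ in $C^1_{\rm loc}(\R^k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The closure is a vector space that contains $x\mapsto\cosh(x\cdot\zeta)$ for all $\zeta$ near $0$. It thus contains the derivatives of these functions in $\zeta$ at $0$, and hence all even polynomials.

(b) Approximate $\mathfrak n$ weakly by an even sum of $O(n)$ atoms of mass $1/n$, arranged in opposite pairs. Move the atoms by $O(1/n)$, symmetrically, to distinct points of $n^{-2}\Z^k$. Weak convergence with bounded supports gives the convergence of the transforms.
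\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:prescribe}]
Let $t_j>0$ be the radius of the sphere $\{r_j\hat{\mathfrak m}=R_0\}$. These radii are distinct. We can thus choose a smooth even function $\Pi$ on $\R^k$ such that each function $\alpha\mapsto\Pi(t_j\alpha)$ on $\Sph^{k-1}$ has $0$ as a regular value and has $X_j$ as its sublevel set at $0$. The homeomorphism type of a regular sublevel set is unchanged by $C^1$-small perturbations. By Lemma~\ref{l:approx}(a), we may therefore assume that $\Pi=\hat{\chi\mathfrak m}$.

For small $\epsilon>0$, put $\mathfrak m_+=\mathfrak m$ and $\mathfrak m_-=\kappa(1+\epsilon\chi)\mathfrak m$. These are positive measures, and $\hat{\mathfrak m}_--\kappa\hat{\mathfrak m}_+=\epsilon\kappa\Pi$. Let $S_\pm$ be the sets that Lemma~\ref{l:approx}(b) associates with $\mathfrak m_\pm$ and $n$. Define $S$ by \eqref{e:S}, and consider the weight $r_j\one_S/|S|$.

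The function $\rho$ is homogeneous of degree $1$. It is $C^1$ on $(0,\infty)^2$ by the envelope theorem, since $T_\tau$ has a unique minimiser. As $|S|=2k+2d|S_+|+2|S_-|$, we have, in $C^1_{\rm loc}$,
\[
\lambda(x/n^2)\xrightarrow[n\to\infty]{}\frac{r_j\,\rho\big(\hat{\mathfrak m}_+(x),\hat{\mathfrak m}_-(x)\big)}{2d+2\hat{\mathfrak m}_-(0)}\xrightarrow[\epsilon\to0]{}\frac{r_j\hat{\mathfrak m}(x)}{R_0}.
\]
Take $\epsilon$ small and then $n$ large. Then $\lambda(0)<1$, which means $r_j<R$. By the implicit function theorem, $n^2\partial D=\{t(\alpha)\alpha:\alpha\in\Sph^{k-1}\}$, where $t(\cdot)$ is as close as we wish to the constant $t_j$ in $C^1$. Moreover, for fixed $\epsilon$,
\[
\Pi_n(x):=\frac{|S|}{r_jn\epsilon\kappa}\,(p_--\kappa p_+)(x/n^2)\xrightarrow[n\to\infty]{}\Pi(x)\qquad\text{in }C^1_{\rm loc}.
\]
Radial projection identifies $E$ with $\{\alpha:\Pi_n(t(\alpha)\alpha)\le0\}$. The function defining this set is $C^1$-close to $\alpha\mapsto\Pi(t_j\alpha)$. Hence $E$ is homeomorphic to $X_j$. The same $\epsilon$ and $n$ work for all of the finitely many indices $j$.
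\end{proof}

\appendix
\section{Standard facts on lattice walks}\label{s:app}

\begin{lemma}[Lattice Green's functions]\label{l:lattice}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item We have $\cG_a^\pm\le\cG_0^\pm$ and $\sum_{a'}\cG^\pm_{a-a'}\cG^\pm_{a'}=-(\cG^\pm_a)'$. The function $\cG^+_a$ belongs to $C^\beta([2d,\infty))$ for $0\le\beta<d/2-1$.
\item The series $\sum_nM_n^\pm w^{1-n}$ equals $w-f_\pm(w)$ for $w\ge2d_\pm$ and diverges for $0<w<2d_\pm$. In particular $f_+$ is concave and $f_+'>1$.
\item Let $x$ be interior to $D$. If $a\in A_+$ tends to infinity and $a/|a|\to\alpha$, then $|a|^{-1}\log\cG_a^+(w_+)\to-y(x,\alpha)\cdot\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The ratio $\cG_a^\pm/\cG_0^\pm$ is a hitting probability for a killed walk. The identity follows by cutting a path of length $n$ at one of its $n+1$ vertices. Since $N_n^+(a)\le C(2d)^nn^{-d/2}$, the $n$-th term of $\cG_a^+$ has $C^\beta$ norm $O(n^{\beta-d/2})$.

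(b) The equality is the renewal equation. Every loop has a cyclic shift whose first coordinate stays nonnegative. Adding a first and a last step gives $M^\pm_{n+2}\ge N_n^\pm(0)/n$, which proves the divergence.

(c) This is a weak form of the theorem of Ney and Spitzer \cite{NS}. With $y=y(x,\alpha)$, the function $w_+\cG^+_a(w_+)e^{y\cdot a}$ is the Green's function of a random walk whose drift is a positive multiple of $\alpha$. It is bounded. By the law of large numbers and Harnack's inequality, it is at least $e^{-o(|a|)}$.
\end{proof}

The last statement is the classical local limit theorem; see \cite[\S7]{Spitzer}. Its Fourier proof is uniform under the hypotheses below, because the characteristic functions are bounded in modulus by $e^{-c|t|^2}$ on $[-\pi,\pi]^n$ and have uniform second-order expansions.

\begin{lemma}[Uniform local bounds]\label{l:llt}
Consider a family of probability measures $\nu$ on $\Z^n$ with uniformly bounded moments of some order greater than $2$. Suppose that they are bounded below by a positive constant on a fixed generating set containing $0$. Then $\sup_z\nu^{*N}(z)\le CN^{-n/2}$ for $N\ge1$. Moreover, $\nu^{*N}(z)\ge cN^{-n/2}$ if $N\ge C$ and $z$ is within distance $\sqrt N$ of the mean of $\nu^{*N}$.
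\end{lemma}

\end{document}
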